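\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Approach to equilibrium of continuous systems with Lennard-Jones type interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Infinitely many Brownian particles in $\R^d$, $d\geq2$, with a Lennard-Jones type interaction are shown to relax to equilibrium at every temperature and every density. For ergodic initial states with finite free energy and a local moment bound, the free energy tends to its thermodynamic value, at a logarithmic rate if the initial density fluctuations decay mildly. All limit states are Gibbs measures with the activity fixed by the initial density.
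\end{abstract}

\section{Introduction}

A state of a classical continuous system is a probability measure $\mu$ on the space $\Gamma$ of locally finite configurations in $\R^d$. It may be described by its Bogoliubov functional $L_\mu(\theta)=\int_\Gamma\prod_{x\in\gamma}(1+\theta(x))\,d\mu(\gamma)$. Kondratiev, Kuna and Oliveira \cite{KKO} characterized Gibbs states by an equation for this functional, and derived an evolution equation for it from the gradient diffusion
\begin{equation}\label{sde}
dx_k(t)=-\frac\beta2\sum_{j\neq k}\nabla V(x_k(t)-x_j(t))\,dt+dW_k(t),\qquad k\in\mathbb N .
\end{equation}
The basic question linking the two equations is whether (\ref{sde}) carries a state far from equilibrium to a Gibbs state. We prove that it does, for a class of potentials containing $V(x)=|x|^{-12}-|x|^{-6}$ in dimensions two and three. Nothing is assumed about the temperature, the density or the phase diagram.

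The equilibrium version of (\ref{sde}) was constructed in \cite{Lan}, \cite{Osa}, \cite{Yos}, \cite{AKR}. Non-equilibrium solutions were obtained by Fritz \cite{Fri} for smooth potentials of finite range and $d\leq4$, and evolutions of correlation functions for singular potentials in \cite{KRR}. In the setting of \cite{Fri}, translation invariant stationary states of finite specific entropy are canonical Gibbs measures \cite{FRZ}. This rests on the free energy method of Holley \cite{Hol}. For dynamics without a conservation law the method also shows that Gibbs measures attract; see \cite{HL} and \cite{JKSZ} for recent work on lattice diffusions and continuum birth-and-death processes.

For (\ref{sde}) two difficulties remain. The first is that particles are conserved, so that every mixture of Gibbs measures with different activities is stationary. Vanishing dissipation therefore does not prevent the system from splitting into growing regions with different pressures. The second is that energy may collect on a sparse set, where it is locally invisible but still carries stress. The control of such concentrations is a known obstacle in the theory of hydrodynamic limits. Varadhan's theorem \cite{Var} is one-dimensional, and its extension in \cite{BL} concerns smooth profiles in the one phase region. For deterministic hypersingular gradient flows see \cite{MS}.

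The main result of this work (Theorem \ref{main}) is the following. Let $\mu$ be a translation invariant state with density $\rho$, finite specific entropy and energy, and a local moment bound. Then (\ref{sde}) has a global solution with initial law $\mu$, and its law $\mu_t$ at time $t$ satisfies
\[
0\leq F(\mu_t)-\phi(\rho)\leq C\Big(\frac1{\log t}+\Delta_\mu(t^{1/4})\Big)^{\delta}.
\]
Here $F$ is the specific free energy, $\phi$ is the thermodynamic free energy, and $\Delta_\mu(R)$ is the mean density fluctuation of $\mu$ at scale $R$. The exponent $\delta>0$ does not depend on $\beta$ or $\rho$. If $\mu$ is ergodic, the right-hand side tends to zero and every limit point of $\mu_t$ is a Gibbs measure with density $\rho$ and activity $e^{\phi'(\rho)}$. Thus no supercooled or glassy state in this class can retain an excess of free energy for ever. A corresponding bound holds on tori, uniformly in their size (Theorem \ref{torus}).

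Concentration of the energy is excluded in Section \ref{S3}, which is the central step. A strongly compressed particle either has a direction in which it buckles, or is braced by its neighbours in all directions. Particles of the first kind cost Fisher information. Those of the second kind are pulled apart by a monotone Lipschitz vector field, obtained from a transport problem. Testing positive stresses against gradients of convex functions is the idea behind Serre's compensated integrability \cite{Ser}. The pairing of transport with Fisher information is that of \cite{OV}, and the Lipschitz property of barycentric transport comes from \cite{GJ}. Section \ref{S4} contains quantitative counterparts of the one-block and two-block estimates of \cite{GPV}, the second one based on a test field familiar from compressible fluids \cite{Lio}. The dynamics enters only in Section \ref{S5}.

\section{Configuration spaces and free energy}\label{S2}

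Let $d\geq2$. We endow $\Gamma$ with the vague topology and denote by $\lambda=\sum_n\frac1{n!}dx^{\otimes n}$ the Lebesgue-Poisson measure on finite configurations. Let $V(x)=v(|x|)$ with $v\in C^\infty((0,\infty))$. We fix $\alpha>d$ and $0<\kappa<1$, put $\psi(r)=r^{-\alpha}$ for $r\leq1$ and $\psi(r)=r^{-d-\kappa}$ for $r\geq1$, and assume that for some $C_0$:
\begin{enumerate}
\item $-v'(r)\geq C_0^{-1}r^{-\alpha-1}$ for $0<r\leq1$;
\item $|v(r)|+r|v'(r)|+r^2|v''(r)|\leq C_0\psi(r)$ for $r>0$.
\end{enumerate}
The range $r\leq1$ in Assumption 1 only fixes the unit of length. Since $\beta V$ satisfies the same assumptions, we set $\beta=1$. We write $m=1+\alpha/d$, so that $2<m<\alpha$, and we fix a number $p>m$.

The positive constants $C,c$ may change from line to line. They depend only on $d,V,p$ and on the bound $M$ when one is specified. The small exponent $\delta>0$ may also change, and depends only on $d,\alpha,\kappa,p$.

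For a configuration $\{x_i\}$ let $x_{ij}=x_j-x_i$, $r_{ij}=|x_{ij}|$, $\hat x_{ij}=x_{ij}/r_{ij}$ and $r_i=\min(1,\min_{j\neq i}r_{ij})$. The letters $Q,Q'$ denote unit cubes of the integer grid, $n_Q$ is the number of points in $Q$, and
\[
U_Q=\sum_{x_i\in Q}r_i^{-\alpha},\qquad J_{QQ'}=(1+\mathrm{dist}(Q,Q'))^{-d-\kappa}.
\]
For $B=[0,\ell)^d$ with integer $\ell$ one has
\begin{equation}\label{surf}
\sum_{Q\subset B}\ \sum_{Q'\not\subset B}J_{QQ'}\leq C\ell^{d-\kappa}.
\end{equation}
For a finite configuration we put $H=\sum_{i<j}V(x_{ij})$ and $U=\sum_ir_i^{-\alpha}$.

\begin{lemma}\label{geom}
(i) $n_Q^m\leq CU_Q$, and $U_Q^q\leq C\sum_{x_i\in Q}r_i^{d-q(d+\alpha)}$ for $1\leq q\leq2$.

\noindent(ii) The sum of $\psi(r_{ij})$ over $x_i\in Q$, $x_j\in Q'$, $j\neq i$, is at most $CJ_{QQ'}(U_Q+U_{Q'})$. The pairs with $r_{ij}\geq1$ contribute at most $CJ_{QQ'}n_Qn_{Q'}$.

\noindent(iii) For a configuration of $N$ points, $cU-CN\leq H\leq CU$.
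\end{lemma}

\begin{proof}
The balls of radius $r_i/2$ around the $x_i$ are disjoint, so $\sum_{x_i\in Q}r_i^d\leq C$. H\"older's inequality with the weights $r_i^d$ gives (i). In (ii) the second claim is clear, and $n_Qn_{Q'}\leq n_Q^2+n_{Q'}^2\leq C(U_Q+U_{Q'})$. We attribute a pair with $r_{ij}<1$ to $i$ if $r_i\leq r_j$. The partners attributed to $i$ are $r_i$-separated from each other and from $x_i$. As $\alpha>d$, they contribute at most $Cr_i^{-\alpha}$. This proves (ii) and the upper bound in (iii). Finally, $v(r)\geq cr^{-\alpha}1_{\{r\leq1\}}-C(1+r)^{-d-\kappa}$ gives $H\geq cU-C\sum_Qn_Q^2$. The lower bound follows from (i) and $m>2$.
\end{proof}

A translation invariant state $\mu$ will be called homogeneous, and $\int n_Q\,d\mu$ is its density. If $\int U_Q\,d\mu<\infty$, its specific free energy is $F(\mu)=s(\mu)+e(\mu)$, where
\[
s(\mu)=\lim_{\ell\to\infty}\frac1{\ell^d}\int\log\frac{d\mu^B}{d\lambda}\,d\mu^B,\qquad
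e(\mu)=\frac12\int\sum_{x_i\in Q}\sum_{j\neq i}V(x_{ij})\,d\mu .
\]
Here $\mu^B$ is the projection onto $B=[0,\ell)^d$, and the entropy is $+\infty$ if $\mu^B$ has no density. By superadditivity the limit is also the supremum over $\ell$. For a bounded set $\Lambda$ and small real $s$ let
\[
a_s(n,\Lambda)=-\log\frac1{n!}\int_{\Lambda^n}e^{-H-sU}dx .
\]
Our potentials are superstable, regular and non-integrably divergent at the origin. Hence the following known results apply; for the variational principle without momenta see also \cite{FHJ}.

\begin{theorem}\label{known}(\cite{Ru69}, \cite{Ru70}, \cite{Ge94}, \cite{Ge95})
Along growing cubes with $n/|\Lambda|\to\rho$ the limit $\phi(\rho)=\lim a_0(n,\Lambda)/|\Lambda|$ exists. The function $\phi$ is convex and continuous on $[0,\infty)$, differentiable on $(0,\infty)$, and $\phi(0)=0$. A homogeneous state $\mu$ with density $\rho>0$ and $\int U_Q\,d\mu<\infty$ satisfies $F(\mu)\geq\phi(\rho)$. If equality holds, $\mu$ is a tempered Gibbs measure with activity $e^{\phi'(\rho)}$.
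\end{theorem}

We need a rate in this limit. An $\ell$-cell is a translate $\Lambda$ of $(\Id+S)[0,\ell)^d$ with $\|S\|\leq1/2$. We denote by $\Lambda^-$ the cell shrunk about its centre by the factor $1-\ell^{-1/2}$. Given $n$, we write $\varrho=n/\ell^d$ and $\mathcal E=\ell^d(1+\varrho^m)$.

\begin{lemma}\label{thermo}
There is $s_0>0$ such that for all large $\ell$, all $\ell$-cells $\Lambda$ and all $n$:

\noindent(i) $c\mathcal E-C\ell^d\leq a_s(n,\Lambda)\leq C\mathcal E$ and $0\leq\partial_sa_s(n,\Lambda)\leq C\mathcal E$ for $|s|\leq s_0$;

\noindent(ii) $a_0(n,\Lambda)\geq|\Lambda|\phi(n/|\Lambda|)-C\ell^{-\delta}\mathcal E$;

\noindent(iii) $a_s(n,B^-)\leq\ell^d\phi(\varrho)+C(s+\ell^{-\delta})\mathcal E$ for $0\leq s\leq c$, if $B=[0,\ell)^d$ and $\ell$ is a power of two.
\end{lemma}

\begin{proof}
(i) The lower bound follows from Lemma \ref{geom}, which gives $U\geq c\ell^d\varrho^m$, and from $|\Lambda|^n/n!\leq e^{|\Lambda|}$. For the upper bound put one point in each of $n$ fixed cubes of side $c(1+\varrho)^{-1/d}$, separated by at least their side length. Both bounds hold for $|s|\leq2s_0$ if $s_0$ is small, and concavity in $s$ then bounds the derivative.

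(ii) A dilation by the factor $1-\ell^{-1/2}$ changes $H$ and the logarithm of the volume element by at most $C\ell^{-1/2}U$. Hence, by (i),
\begin{equation}\label{shrink}
a_s(n,\Lambda^-)\leq a_0(n,\Lambda)+C(s+\ell^{-1/2})\mathcal E,\qquad 0\leq s\leq c .
\end{equation}
Let $\Lambda_k$ be disjoint $\ell$-cells in a set $\Lambda'$. The interaction between configurations in the different $\Lambda_k^-$ is at most $C\ell^{-\kappa/2}U$. Therefore
\begin{equation}\label{glue}
a_0\Big(\sum_kn_k,\Lambda'\Big)\leq\sum_k\big(a_0(n_k,\Lambda_k)+C\ell^{-\kappa/2}\mathcal E_k\big).
\end{equation}
Tiling a growing cube with translates of $\Lambda$, each with $n$ points, gives (ii).

(iii) Let $l$ be a power of two comparable to $\sqrt\ell$, and consider the $l^d$ integer translates of the grid of mesh $l$. Two unit cubes with centres at distance $r$ are separated by a fraction at most $C\min(1,r/l)$ of these grids. Since $v(r)\geq-C(1+r)^{-d-\kappa}$, every finite configuration admits a grid for which $H\geq\sum_k(H_k-s_1U_k)$. Here $s_1=Cl^{-\kappa}$, and $H_k,U_k$ refer to the points in the $k$-th block.

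Put $b(j)=a_{-s_1}(j,[0,l)^d)-2\log(1+j)$. By (i), $b$ grows superlinearly. So there is an affine function $b_0\leq b$ which equals $b$ at integers $j_1\leq\varrho l^d\leq j_2$. Also by (i), the slope of $b_0$ is at most $C(1+\varrho)^{m-1}$, and hence $j_2\leq C(1+\varrho)l^d$. If a cube $\Lambda'$ is covered by $k$ blocks of each grid, summation over the grids and the occupation numbers gives
\[
e^{-a_0(N,\Lambda')}\leq l^d\Big(\sum_{j\geq0}(1+j)^{-2}\Big)^ke^{-kb_0(N/k)}.
\]
Letting $\Lambda'$ grow at density $\varrho$ we find $b_0(\varrho l^d)\leq l^d\phi(\varrho)+1$.

Now distribute $n$ points among the $(\ell/l)^d$ blocks of $B$ so that each block gets $j_1$ or $j_2$ points, except for one which gets an intermediate number. By (\ref{glue}) and (i),
\[
a_0(n,B)\leq(\ell/l)^db_0(\varrho l^d)+C\big(l^{-\kappa/2}+(l/\ell)^d\big)\mathcal E .
\]
Together with (\ref{shrink}) this proves (iii).
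\end{proof}

In particular $-C\leq\phi(\varrho)\leq C(1+\varrho^m)$. By convexity, the pressure $P(\varrho)=\varrho\phi'(\varrho)-\phi(\varrho)$, $P(0)=0$, is non-decreasing and satisfies $0\leq P(\varrho)\leq C(1+\varrho^m)$.

\section{Non-concentration of the energy}\label{S3}

Let $L\geq4$ be a power of two and $\T=\R^d/L\mathbb Z^d$. We identify $N$ points of $\T$ with a periodic configuration in $\R^d$. In sums, $i$ runs over one period and $j$ over all other points of the periodic configuration. With $H=\frac12\sum_i\sum_jV(x_{ij})$ and $U=\sum_ir_i^{-\alpha}$, Lemma \ref{geom} remains valid.

A periodic state is a translation invariant probability density $f$ with respect to $\lambda$ on the finite configurations of $\T$. We call it regular if on each $\T^N$ it either vanishes or is smooth and positive outside the collision set. We write $\E$ for its expectation, $\|\cdot\|_q$ for the corresponding norms, and $\langle\,\cdot\,\rangle=L^{-d}\E$. Its density, free energy and Fisher information are
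\[
\rho=\langle N\rangle,\qquad\mathcal F(f)=\langle\log f+H\rangle,\qquad I(f)=\langle|b|^2\rangle,
\]
where $b=(b_i)=\nabla\log f+\nabla H$. Since $\lambda$ has total mass $e^{L^d}$, Lemma \ref{geom} gives
\begin{equation}\label{coerc}
\mathcal F(f)\geq c\langle U\rangle-C(1+\rho).
\end{equation}

Let $f$ be regular, with $\langle U\rangle$ and $I(f)$ finite. Let $Y=(Y_i)$ be a Lipschitz vector field on $\T^N$ for which $|Y_j-Y_i|/r_{ij}$ is bounded. Then
\begin{equation}\label{ibp}
\E[\dv Y-Y\cdot\nabla H\mid N]=-\E[Y\cdot b\mid N].
\end{equation}
Indeed, $Y\cdot\nabla H=\frac12\sum_i\sum_j\nabla V(x_{ij})\cdot(Y_j-Y_i)$ is integrable, and one may integrate by parts after a cut-off at $\min_ir_i\approx\varepsilon$. The gradient of the cut-off tends to zero in $L^2$, because the event $\min_ir_i\leq\varepsilon$ has probability $O(\varepsilon^\alpha)$ and $\alpha>2$.

\begin{definition}
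Given $\eta>0$, the particle $i$ is called braced if
\[
\sum_{j:\,r_{ij}\leq1}r_{ij}^{-\alpha-2}(e\cdot\hat x_{ij})^2\geq\eta\,r_i^{-\alpha-2}
\]
for all unit vectors $e$. Otherwise it is called loose.
\end{definition}

\begin{lemma}\label{loose}
If $\eta$ is small enough, depending on $d$ and $V$, then
\[
\Big\langle\sum_{i\ \mathrm{loose}}r_i^{-\alpha-2}\Big\rangle\leq C\big(\langle U\rangle+I(f)\big).
\]
\end{lemma}

\begin{proof}
Put $A_i=\sum_jr_{ij}^{-\alpha-2}$, $G_i=\sum_j(1+r_{ij})^{-d-2}$ and
\[
\Xi_i(e)=A_i^{-1}\Big(G_i+\sum_jr_{ij}^{-\alpha-2}(e\cdot\hat x_{ij})^2\Big).
\]
Let $\partial$ be the derivative in $x_i$ in the direction $e$. By Assumptions 1 and 2,
\[
v''(r)t^2+\frac{v'(r)}r(1-t^2)\leq r^{-\alpha-2}(Ct^2-c)+C(1+r)^{-d-2},\qquad|t|\leq1 .
\]
Hence $\partial^2H\leq(C\Xi_i(e)-c)A_i$. We fix $\eta$ so small that $\partial^2H\leq-cA_i$ whenever $\Xi_i(e)\leq4\eta$.

Let $0\leq\vartheta\leq1$ be a Lipschitz function vanishing near the collision set. Apply (\ref{ibp}) to the field whose only non-zero component is $Y_i=\vartheta^2(\partial H)e$. Conditionally on $N$ we obtain
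\begin{align*}
-\E[\vartheta^2\partial^2H]&=\E\big[\vartheta\,\partial H\,(2\partial\vartheta+\vartheta\,e\cdot b_i)-(\vartheta\,\partial H)^2\big]\\
&\leq\E\big[2(\partial\vartheta)^2+|b_i|^2\big].
\end{align*}
Take for $\vartheta$ a Lipschitz function of $\Xi_i(e)$ which equals $1$ on $[0,3\eta]$ and $0$ on $[4\eta,\infty)$, so that $|\partial\vartheta|\leq C/r_i$. After inserting and removing the cut-off used for (\ref{ibp}), we get
\[
\Big\langle\sum_iA_i1_{\{\Xi_i(e)\leq3\eta\}}\Big\rangle\leq C\big(\langle U\rangle+I(f)\big).
\]
Note that $r_i^{-\alpha-2}\leq A_i+1$. A loose particle therefore satisfies either $r_i^{-\alpha-2}\leq C(1+G_i)$, or $r_i^{-\alpha-2}\leq A_i$ and $\Xi_i(e)\leq2\eta$ for some $e$. In the first case we use $\sum_i(1+G_i)\leq CU$. In the second case $\Xi_i(e')\leq3\eta$ for some $e'$ in a fixed finite $\eta/2$-net of the sphere, and we sum the last estimate over the net.
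\end{proof}

To treat the braced particles we spread each particle into a cloud. For probability densities $\nu_1,\dots,\nu_N$ on $\R^d$ let $\nu$ be the periodization of $\sum_i\nu_i$. For $\tau\geq1$ define
\begin{equation}\label{w}
w_\tau(x)=\min_{(\nu_i)}\Big\{\frac12\sum_i\int|y-x_i|^2\nu_i(y)\,dy+\tau\int_\T\nu^p\Big\}.
\end{equation}
We write $\alpha'=d(p-1)$, so that $\alpha'>\alpha$.

\begin{lemma}\label{field}
For $K,\tau\geq1$ there is a Lipschitz vector field $Y$ on $\T^N$ with $\dv Y\geq-dN$, $|Y_j-Y_i|\leq3Kr_{ij}$ and $|Y|^2\leq4w_\tau$, such that for $0<\varepsilon\leq1$
\[
cK\sum_{\substack{i\ \mathrm{braced}\\ r_i\leq\varepsilon}}r_i^{-\alpha}\leq-Y\cdot\nabla H+CK^{2/m}(U+L^d)+CK^{1+\alpha'}\varepsilon^{\alpha'-\alpha}\frac{w_\tau}\tau .
\]
\end{lemma}

\begin{proof}
Let $y_i$ denote the barycentre of $\nu_i$. Add the term $\frac1{2K}\sum_i|y_i-x_i|^2$ to the convex functional in (\ref{w}). A minimizer exists, since minimizing sequences have bounded $L^p$ norms and second moments. For a minimizer put
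\[
Y_i=y_i-x_i,\qquad z_i=x_i-Y_i/K .
\]
The added term is at most the first term in (\ref{w}), so
\begin{equation}\label{size}
\tfrac12|Y|^2+\tau\int_\T\nu^p\leq2w_\tau .
\end{equation}

By convexity, the minimizer remains one when the added term is replaced by its linearization. Completing the square shows that $(\nu_i)$ solves the problem (\ref{w}) for the points $z_i$. Comparing the solutions which belong to two configurations $x,x'\in\R^{dN}$ gives $(y-y')\cdot(z-z')\geq0$, that is,
\[
\big((Y-Y')+(x-x')\big)\cdot\big(K(x-x')-(Y-Y')\big)\geq0 .
\]
Thus $Y-Y'$ lies in the ball having the segment from $-(x-x')$ to $K(x-x')$ as a diameter. It follows that $Y$ is uniquely determined, periodic and $K$-Lipschitz, and that $\dv Y\geq-dN$.

For fixed $\nu$ the $\nu_i$ form an optimal transport plan on $\T$. By Kantorovich duality there is a convex function $\Phi$ on $\R^d$, with $\Phi(y)-|y|^2/2$ periodic, such that $z_i\in\partial\Phi(y)$ for $\nu_i$-a.a.\ $y$. The set of these $y$ is closed and convex, so $z_i\in\partial\Phi(y_i)$. Let $\Psi$ be the Legendre transform of $(K\Phi(y)+|y|^2/2)/(K+1)$. Since $(K+1)x_i=Kz_i+y_i$, we have
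\begin{equation}\label{Psi}
y_i=\nabla\Psi(x_i),\qquad0\leq D^2\Psi\leq K+1,\qquad\int_\T\triangle\Psi=dL^d .
\end{equation}
In particular $|Y_j-Y_i|\leq3Kr_{ij}$. Write $y_{ij}=y_j-y_i$ and $z_{ij}=z_j-z_i$. Then $x_{ij}\cdot y_{ij}\geq0$ and $Y_j-Y_i=y_{ij}-x_{ij}$. Assumptions 1 and 2 yield
\begin{equation}\label{split}
-Y\cdot\nabla H\geq c\sum_i\sum_{j:\,r_{ij}\leq1}\frac{x_{ij}\cdot y_{ij}}{r_{ij}^{\alpha+2}}-CU-C\sum_i\sum_{j:\,r_{ij}>1}\psi(r_{ij})\frac{|y_{ij}|}{r_{ij}} .
\end{equation}

We begin with the last sum, which contains the attractive forces. The oscillation of $\nabla\Psi$ on a ball of radius $r$ is at most $Cr$ times the mean of $\triangle\Psi$ on the doubled ball. To see this, subtract an affine function, apply Poincar\'e's inequality twice, and use the interior bound for the gradient of a convex function by its $L^1$ norm. So for $x_i\in Q$ and $r_{ij}>1$ the ratio $|y_{ij}|/r_{ij}$ is at most $C$ times the infimum over $Q$ of the Hardy-Littlewood maximal function of $\triangle\Psi$. Apply Lemma \ref{geom}(ii), H\"older's inequality with exponents $m$, $m$ and $s=m/(m-2)$, and the maximal inequality. By (\ref{Psi}) the last sum in (\ref{split}) is at most
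\[
C\Big(\sum_{Q\subset\T}n_Q^m\Big)^{2/m}\|\triangle\Psi\|_{L^s(\T)}\leq CU^{2/m}K^{2/m}L^{d/s}\leq CK^{2/m}(U+L^d).
\]

For the first sum in (\ref{split}) consider the norm $|\xi|_i=\int|\xi\cdot(y-y_i)|\nu_i(y)\,dy$ on $\R^d$. Let $\omega_i$ be its maximum on the unit sphere, attained at $e$. Its only subgradient at $e$ is $\omega_ie$, so $|\xi|_i\geq\omega_i|e\cdot\xi|$. By monotonicity of $\partial\Phi$, the function $y\mapsto z_{ij}\cdot(y_j-y)$ is non-negative $\nu_i$-a.e. Its mean absolute deviation is therefore at most twice its mean, that is, $|z_{ij}|_i\leq2z_{ij}\cdot y_{ij}$. Consequently
\[
x_{ij}\cdot y_{ij}=\frac{Kz_{ij}\cdot y_{ij}+|y_{ij}|^2}{K+1}\geq\frac{\omega_i}2\Big|e\cdot x_{ij}-\frac{e\cdot y_{ij}}{K+1}\Big|+\frac{|y_{ij}|^2}{K+1}.
\]
If $|y_{ij}|\leq(K+1)|e\cdot x_{ij}|/2$ we keep the first term, and otherwise the second. In both cases
\[
x_{ij}\cdot y_{ij}\geq\tfrac14(e\cdot\hat x_{ij})^2\min(\omega_ir_i,Kr_i^2).
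\]
Hence every braced particle with $\omega_i\geq Kr_i$ contributes at least $cKr_i^{-\alpha}$ to (\ref{split}).

It remains to consider the particles with $\omega_i<Kr_i$. Half of the mass of $\nu_i$ lies within distance $2d\omega_i$ of $y_i$, so $\int\nu_i^p\geq c\omega_i^{-\alpha'}$. By (\ref{size}) this gives $\sum_i\omega_i^{-\alpha'}\leq Cw_\tau/\tau$. Finally, $\omega_i<Kr_i$ and $r_i\leq\varepsilon$ imply $r_i^{-\alpha}\leq\varepsilon^{\alpha'-\alpha}K^{\alpha'}\omega_i^{-\alpha'}$.
\end{proof}

\begin{proposition}\label{higher}
There is $q\in(1,3/2]$, depending only on $d,\alpha,p$, with the following property. If a regular periodic state satisfies $\langle U\rangle\leq M$, $\langle w_\tau\rangle\leq M\tau$ and $I(f)\leq M/\tau$ for some $\tau\geq1$, then $\|U_Q\|_q\leq C$.
\end{proposition}

\begin{proof}
For the field of Lemma \ref{field}, (\ref{ibp}) and the Schwarz inequality give
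\[
\langle-Y\cdot\nabla H\rangle\leq d\rho+2\sqrt{\langle w_\tau\rangle I(f)}\leq C .
\]
By Lemmas \ref{loose} and \ref{field},
\[
\Big\langle\sum_{i:\,r_i\leq\varepsilon}r_i^{-\alpha}\Big\rangle\leq C\big(\varepsilon^2+K^{2/m-1}+K^{\alpha'}\varepsilon^{\alpha'-\alpha}\big).
\]
For $K=\varepsilon^{-(\alpha'-\alpha)/(2\alpha')}$ the right-hand side is at most $C\varepsilon^{2\delta}$. Summation over dyadic $\varepsilon$ yields $\langle\sum_ir_i^{-\alpha-\delta}\rangle\leq C$. Lemma \ref{geom}(i) and translation invariance complete the proof.
\end{proof}

\section{Local equilibrium and the pressure}\label{S4}

In this section $f$ is a regular periodic state with $M^{-1}\leq\rho\leq M$ and $\|U_Q\|_q\leq M$. The side $\ell\leq L/4$ of the block $B=[0,\ell)^d$ is a sufficiently large power of two. Let $n=\varrho\ell^d$ be the number of particles in $B$, and let $H_B$ and $U_B$ be the values of $H$ and $U$ on this finite configuration. By Lemma \ref{geom}, the $L^q$ norms of $H_B$, $U_B$ and $\mathcal E$ are at most $C\ell^d$.

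Let $g$ be the symmetric density on $B^n$ of the particles in $B$, given $n$ and the configuration in $\T\setminus B$. We define the excess free energy of the block by
\[
X=\log(n!\,g)+H_B-\ell^d\phi(\varrho).
\]

\begin{proposition}\label{block}
There is $A_0$, depending only on $d,\alpha,\kappa,p$, such that $I(f)\leq\exp(-\ell^{A_0})$ implies
\[
\E X\leq C\ell^{d-\delta},\qquad\mathcal F(f)\leq\E\phi(\varrho)+C\ell^{-\delta}.
\]
\end{proposition}

\begin{proof}
We first deduce the second bound from the first. Divide $\T$ into translates of $B$ and condition on their occupation numbers. The chain rule for the entropy, and the fact that conditioning decreases entropy, give $\E\log f\leq(L/\ell)^d\E\log(n!\,g)$. By (\ref{surf}) and Lemma \ref{geom}, the interaction between different blocks contributes at most $C\ell^{-\kappa}$ to $\langle H\rangle$. This proves the implication.

Let $W$ be the sum of the terms of $H$, other than $H_B$, which involve a particle of $B$. Put $\Sigma=\sum_{Q\subset B}\sum_{Q'}J_{QQ'}n_{Q'}^2$, where $Q'$ lies outside $B$ and its periodic copies. By (\ref{surf}), $\E|W|+\E\Sigma\leq C\ell^{d-\kappa}$. Let $r_B=\min_{x_i\in B}r_i$, computed in the whole configuration, and $k=dn$. We may suppose $n\geq1$, since $X=0$ otherwise. The components of $b$ in $B$ form the vector $b_B=\nabla(\log g+H_B+W)$, and $\E|b_B|^2=\ell^dI(f)$.

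\smallskip\noindent\textit{A crude bound.} We have $r_B|\nabla(H_B+W)|\leq C\sum_{x_i\in B}\sum_j\psi(r_{ij})$. Hence the quantity $\Theta=1+\|gr_B\|_{W^{1,1}(B^n)}$ has mean at most $C\ell^d$. The collision set has codimension at least two and does not affect this norm. Gagliardo's inequality on a cube of side $\ell\geq1$ in $\R^k$ reads
\[
\|u\|_{L^{k/(k-1)}}\leq\prod_{a=1}^k\big(\|\partial_au\|_{L^1}+\|u\|_{L^1}\big)^{1/k}.
\]
For $u=gr_B$ it shows that $\Theta'=(gr_B^k\Theta^{-k})^{1/(k-1)}$ has mean at most one. Moreover,
\[
\log g\leq dn\big(\log_+\Theta'+\log\Theta+\log(1/r_B)\big).
\]
The variables $\Theta',\Theta,1/r_B$ and $n$ have means at most $C\ell^d$. So the positive parts of their logarithms have $L^6$ norms at most $C\log\ell$. As $\|n\|_2\leq C\ell^d$ and $q\leq3/2$, we obtain
\begin{equation}\label{crude}
\|X_+\|_q\leq C\ell^{d+1}.
\end{equation}

\smallskip\noindent\textit{A restricted partition function.} Let $A\geq d$ be chosen below. Fix $n\leq\ell^A$ and an exterior configuration with $\Sigma\leq\ell^A$. Define subsets of $B^n$ and a partition function by
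\[
G=\{r_B\geq\ell^{-A}\},\qquad G'=\{r_B\geq\ell^{-4A}\},\qquad Z=\int_Ge^{-H_B-W}dx .
\]
On $(B^-)^n$ we have $|W|\leq sU_B+C\Sigma$ with $s=C\ell^{-\kappa/2}$. Under the probability measure on $(B^-)^n$ proportional to $e^{-H_B-sU_B}$, the mean of $U_B$ equals $\partial_sa_s(n,B^-)\leq C\ell^{Am}$. Since $m<\alpha$, Markov's inequality shows that this measure gives mass at least $1/2$ to $G$. By Lemma \ref{thermo}(iii),
\begin{equation}\label{Z}
-\log(Z/n!)\leq\ell^d\phi(\varrho)+C\ell^{-\delta}\mathcal E+C\Sigma .
\end{equation}

\smallskip\noindent\textit{A Poincar\'e inequality.} Let $x\in G$ and let $z$ be uniform in $B^n$. Along the segment $[x,z]$ the relative position of two particles, one of which may be exterior, moves linearly. Its increment has length at most $C\ell$ and probability density at most $\ell^{-d}$. The particles come within distance $\ell^{-4A}$ only if the increment lies in a cone of aperture $C\ell^{-3A}$. There are at most $C\ell^{2A}$ relevant pairs, and $d\geq2$. Hence $[x,z]\subset G'$ with probability at least $3/4$.

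Two points $x,x'\in G$ are thus joined within $G'$ through $z$ with probability at least $1/2$. Put $u=(ge^{H_B+W})^{1/2}$ and integrate $|\nabla u|^2$ along these paths. On the half of a segment nearer to $z$ we change variables in $z$, and on the other half in $x$ or $x'$. This gives
\[
\int_G\int_G|u(x)-u(x')|^2dx\,dx'\leq8k\ell^2(2\ell)^k\int_{G'}|\nabla u|^2 .
\]
On $G'$ the function $|H_B+W|$ is bounded by a power of $\ell$, and so is $-\log Z$ by (\ref{Z}). Also $4|\nabla u|^2e^{-H_B-W}=g|b_B|^2$. Let $\bar u=Z^{-1}\int_Gue^{-H_B-W}$. Then $\bar u\leq Z^{-1/2}$ and, for some $A'=A'(A,d,\alpha)$,
\[
\int_G(u-\bar u)^2e^{-H_B-W}\leq\exp(\ell^{A'})\int g|b_B|^2 .
\]
Where $u^2>4/Z$ we have $u^2\leq4(u-\bar u)^2$. So the conditional probability of $G\cap\{u^2>4/Z\}$ is at most four times the right-hand side.

\smallskip\noindent\textit{Conclusion.} Let $\mathcal G$ be the event that $n\leq\ell^A$, $\Sigma\leq\ell^A$, $r_B\geq\ell^{-A}$ and $u^2\leq4/Z$. On $\mathcal G$, (\ref{Z}) gives $X\leq C\ell^{-\delta}\mathcal E+C\Sigma+|W|$, and this has mean at most $C\ell^{d-\delta}$. The complement of $\mathcal G$ has probability at most
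\[
C\ell^{d-A}+4\exp(\ell^{A'})\ell^dI(f)\leq C\ell^{d-A}
\]
if $A_0=A'+1$. Choose $A$ with $(A-d)(1-1/q)=d+1$. By (\ref{crude}) and H\"older's inequality, the complement contributes at most $C$ to $\E X$.
\end{proof}

Next we identify the stress tensor of the block,
\[
\sigma_B=\ell^{-d}\Big(n\,\Id-\sum_{\{x_i,x_j\}\subset B}\nabla V(x_{ij})\otimes x_{ij}\Big).
\]

\begin{corollary}\label{stress}
If $I(f)\leq\exp(-\ell^{A_0})$, then $\E|\sigma_B-P(\varrho)\Id|\leq C\ell^{-\delta}$.
\end{corollary}

\begin{proof}
Let $S$ be one of the $2d^2$ matrices $\pm e_a\otimes e_b$, let $0<s\leq1/2$, and put $D=\det(\Id+sS)$. Taylor's formula gives
\[
H_B((\Id+sS)x)-n\log D\leq H_B(x)-s\ell^dS:\sigma_B+Cs^2U_B .
\]
The partition function on $B^n$ of the left-hand side is $\exp(-a_0(n,(\Id+sS)B))$. By convexity, $D\phi(\varrho/D)\geq\phi(\varrho)-(D-1)P(\varrho)$. Lemma \ref{thermo}(ii) and the definition of $X$ therefore imply
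\[
\E\exp\Big(s\ell^dS:(\sigma_B-P(\varrho)\Id)-X-C(s^2+\ell^{-\delta})(U_B+\mathcal E)\Big)\leq1 .
\]
Sum over $S$, keep the largest term, and apply Jensen's inequality. Proposition \ref{block} gives $s\,\E|\sigma_B-P(\varrho)\Id|\leq C(s^2+\ell^{-\delta})$, and we take $s=\ell^{-\delta/2}$.
\end{proof}

It remains to compare distant blocks. Let $h_R$ be the Gaussian kernel of $e^{R^2\triangle}$ on $\R^d$. For a homogeneous state $\mu$ with density $\rho$ we put
\[
\Delta_\mu(R)=\int\Big|\sum_{x\in\gamma}h_R(x)-\rho\Big|\,d\mu(\gamma),
\]
and we define $\Delta_f(R)$ in the same way. By the semigroup property these functions are non-increasing in $R$.

\begin{proposition}\label{static}
If $I(f)\leq\exp(-\ell^{A_0})$ and $1\leq R\leq L$, then
\[
\mathcal F(f)-\phi(\rho)\leq C\big(\ell^{-1}+R\sqrt{I(f)}+\Delta_f(R)\big)^\delta .
\]
\end{proposition}

\begin{proof}
Denote the expression in brackets by $\varepsilon$. Since $\mathcal F(f)\leq C$ by Proposition \ref{block}, we may assume that $\varepsilon$ is small. Let $\chi=\ell^{-d}1_B$, and let $\tilde\chi$ be its convolution with a fixed smooth mollifier supported in the unit ball. Put $\varrho(y)=\sum_{x\in\gamma}\chi(x-y)$ and define $\tilde\varrho(y)$ likewise. Then $\varrho(0)=\varrho$ and $\E|\tilde\varrho(0)-\varrho|\leq C/\ell$.

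For $K\geq M+1$ choose a smooth function $\vartheta$ on $[0,\infty)$ with $\vartheta(a)=a-\rho$ for $a\leq K$, $0\leq\vartheta'\leq1$ and $|\vartheta|\leq2K$. Define
\[
u=\vartheta(\tilde\varrho),\qquad\zeta=-\int_0^{R^2}\nabla h_{\sqrt s}\,ds,\qquad\xi=\zeta*u,\qquad Y_i=(\chi*\xi)(x_i).
\]
Then $\dv\xi=u-h_R*u$, and $\nabla\xi$ is obtained from this function by second order Riesz transforms on $\T$. Hence $\|\nabla\xi(0)\|_r\leq C_rK$ for all $r<\infty$. From $|\zeta(y)|\leq C|y|^{1-d}e^{-|y|/R}$ and $R\leq L$ it follows that $|Y_i|\leq CKR$, and that the periodization of $\chi*\zeta$ is bounded by $C\ell^{1-d}$. As $\int|\nabla\tilde\chi|\leq C/\ell$, the dependence of $u$ on the configuration contributes at most $CN\ell^{-d}$ to $|\dv Y|$. The remaining part of $\dv Y-Y\cdot\nabla H$ equals $\int_\T\sigma:\nabla\xi$, where
\[
\sigma(y)=\varrho(y)\Id-\sum_{\{x_i,x_j\}\subset\gamma}\nabla V(x_{ij})\otimes x_{ij}\int_0^1\chi(x_i+tx_{ij}-y)\,dt .
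\]
By (\ref{ibp}) and translation invariance,
\begin{equation}\label{balance}
|\E[\sigma(0):\nabla\xi(0)]|\leq C\ell^{-d}+CKR\sqrt{I(f)}\leq CK\varepsilon .
\end{equation}

A pair contained in $B$ gives the same contribution to $\sigma(0)$ and to $\sigma_B$. Averaging the other pairs over translations, we find
\[
\E|\sigma(0)-\sigma_B|\leq C\Big\langle\sum_i\sum_j\psi(r_{ij})\min(1,r_{ij}/\ell)\Big\rangle\leq C\ell^{-\kappa}.
\]
For a fixed $t$ and a fixed relative position of $Q$ and $Q'$, at most $C\ell^d$ pairs of cubes contribute to $\sigma(0)$. So Lemma \ref{geom}(ii) and Minkowski's inequality give $\|\sigma(0)\|_q\leq C$. Also $\|P(\varrho)\|_q\leq C$. Interpolation with Corollary \ref{stress} yields $\|\sigma(0)-P(\varrho)\Id\|_{(1+q)/2}\leq C\ell^{-\delta}$. Thus (\ref{balance}) and H\"older's inequality imply
\[
\E\big[P(\varrho)\big(u(0)-h_R*u(0)\big)\big]\leq CK\varepsilon^\delta .
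\]

Since $\vartheta(a)\leq a-\rho$, the positive part of $h_R*u(0)$ has mean at most $\Delta_f(R)$. The variable $|u(0)-\vartheta(\varrho)|$ has mean at most $C/\ell$. Both are bounded by $4K$, and $P\geq0$. H\"older's inequality therefore gives $\E[P(\varrho)\vartheta(\varrho)]\leq CK\varepsilon^\delta$. Moreover $-\E\vartheta(\varrho)\leq\E(\varrho-K)_+\leq C/K$. Hence
\begin{equation}\label{mono}
\E\big[(P(\varrho)-P(\rho))\vartheta(\varrho)\big]\leq CK\varepsilon^\delta+C/K,
\end{equation}
and the integrand is non-negative.

Put $\phi(a|\rho)=\phi(a)-\phi(\rho)-\phi'(\rho)(a-\rho)\geq0$. A direct computation shows that for $a>0$
\[
(P(a)-P(\rho))(a-\rho)=\rho\,\phi(a|\rho)+a\,\phi(\rho|a)\geq\rho\,\phi(a|\rho),
\]
and the two outer expressions agree at $a=0$. We use (\ref{mono}) on $\{\varrho\leq K\}$ and $\|\varrho^m\|_q\leq C$ on $\{\varrho>K\}$. This gives
\[
\E\phi(\varrho)-\phi(\rho)=\E\phi(\varrho|\rho)\leq CK\varepsilon^\delta+CK^{-\delta}.
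\]
Take $K=\varepsilon^{-\delta/2}$ and apply Proposition \ref{block}.
\end{proof}

\section{Stochastic dynamics}\label{S5}

\subsection{Periodic dynamics}

On $\T^N$ the system (\ref{sde}) reads $dx=-\frac12\nabla H\,dt+dW$. We recall standard properties of this diffusion, see \cite{FOT}. It is reversible with respect to $e^{-H}dx$. Since $e^{-H}$ vanishes to infinite order on the collision set, this set has zero capacity, and it is not hit if the initial law is absolutely continuous. A periodic state $f_0$ thus evolves into periodic states $f_t$, which are regular for $t>0$ by local parabolic regularity. They satisfy the dissipation inequality
\begin{equation}\label{diss}
\mathcal F(f_t)+\frac12\int_s^tI(f_r)\,dr\leq\mathcal F(f_s),\qquad0\leq s\leq t .
\end{equation}
We assume that
\begin{equation}\label{init}
M^{-1}\leq\rho\leq M,\qquad\mathcal F(f_0)\leq M,\qquad\int n_Q^pf_0\,d\lambda\leq M .
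\end{equation}
By (\ref{coerc}) and (\ref{diss}), $\langle U\rangle\leq C$ at all times and $\int_0^\infty I(f_t)\,dt\leq C$. Paths are lifted to $\R^d$, and we also use $\E$ and $\langle\,\cdot\,\rangle$ on path space.

\begin{lemma}\label{paths}
For every $T$ there is a decomposition
\[
x_i(t)-x_i(0)=\tfrac12W_i(t)+\tfrac12W_i'(t)+D_i(t),\qquad0\leq t\leq T,
\]
in which $W'$ has, given $N$, the law of a Brownian motion and
$\langle\sum_i\int_0^T|\dot D_i|^2dt\rangle\leq C$. In particular, $\langle\sum_i|x_i(t)-x_i(0)|^2\rangle\leq Ct$.
\end{lemma}

\begin{proof}
We use the time reversal argument of \cite{LZ}. Put
\[
\widetilde W(t)=x(t)-x(0)-\frac12\int_0^t\nabla H(x(s))\,ds,
\]
so that $x(t)-x(0)=\frac12(W(t)+\widetilde W(t))$. Consider the stationary process with the same distribution of $N$. For this process $\widetilde W(T-t)-\widetilde W(T)$ is the Brownian motion driving the reversed path, so $\widetilde W$ has the Wiener law. The relative entropy of our process with respect to the stationary one equals that of the initial laws. It is at most $CL^d$ by (\ref{coerc}) and (\ref{init}). The same bound holds, on average over $N$, for the law of $\widetilde W$ with respect to the Wiener measure. By F\"ollmer's theorem \cite{Fol}, a process with relative entropy $h$ is a Brownian motion plus an absolutely continuous process whose expected squared Cameron-Martin norm is $2h$.
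\end{proof}

\begin{theorem}\label{torus}
Under the conditions (\ref{init}), for all $3\leq T\leq L$ and all $t\geq T$,
\[
\mathcal F(f_t)-\phi(\rho)\leq C\Big(\frac1{\log T}+\Delta_{f_0}(T^{1/4})\Big)^\delta ,
\]
with $C$ independent of $L$.
\end{theorem}

\begin{proof}
We may assume that $T$ is large. Since $I(f_t)$ is integrable in time, there is $\tau\in[\sqrt T,T]$ with $\tau I(f_\tau)\leq C/\log T$. In (\ref{w}) take for $\nu_i$ the indicator function of the unit cube containing $x_i(0)$. Lemma \ref{paths} and (\ref{init}) give $\langle w_\tau(x(\tau))\rangle\leq C\tau$. By Proposition \ref{higher}, the state $f_\tau$ satisfies the standing assumptions of Section \ref{S4}.

As $I(f_\tau)\leq T^{-1/2}$, Proposition \ref{static} applies with a power of two $\ell$ comparable to $(\log T)^{1/A_0}$. We choose $R=\sqrt\tau(\log T)^{1/4}$, which lies in $[T^{1/4},L]$. Then $R\sqrt{I(f_\tau)}\leq C(\log T)^{-1/4}$. Since $\int|\nabla h_R|\leq C/R$, translation invariance and Lemma \ref{paths} give
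\begin{align*}
\Delta_{f_\tau}(R)&\leq\Delta_{f_0}(R)+\frac CR\Big\langle\sum_i|x_i(\tau)-x_i(0)|\Big\rangle\\
&\leq\Delta_{f_0}(T^{1/4})+C(\log T)^{-1/4}.
\end{align*}
This proves the estimate at time $\tau$, and (\ref{diss}) extends it to all later times.
\end{proof}

\subsection{Non-equilibrium dynamics of the infinite system}

\begin{definition}
A homogeneous state $\mu$ with density $\rho>0$ is called admissible if $s(\mu)<\infty$ and $\int(U_Q+n_Q^p)\,d\mu<\infty$ for some $p>1+\alpha/d$.
\end{definition}

No smallness or mixing condition is involved. For example, a homogeneous state of positive density is admissible if its correlation functions satisfy $k_\mu(\eta)\leq C^{|\eta|}e^{-aH(\eta)}$ with some $a>0$, a bound of the type used in \cite[Section 5.2]{KKO}. Indeed, stability gives $d\mu^B/d\lambda\leq k_\mu\leq C^{|\eta|}$, which controls the entropy and all moments of $n_Q$, while the two-point function controls $U_Q$.

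Let $\mu$ be admissible. Restrict a sample of $\mu$ to $[0,L-1)^d$, repeat it with period $L$, and apply a uniform random translation. Call the resulting periodic state $f_0^L$. Restriction and repetition do not decrease any $r_i$, and averaging over translations does not increase $\int f\log f\,d\lambda$. Hence (\ref{init}) holds uniformly in $L$. On bounded sets $f_0^L$ converges to $\mu$ in total variation. By the moment bound, its density tends to $\rho$ and $\Delta_{f_0^L}(R)\to\Delta_\mu(R)$ for each $R$.

We run the periodic dynamics from $f_0^L$. All its particles, including the periodic copies, are labelled by increasing initial distance from the origin. This defines processes $(x_k^L,W_k^L)_{k\in\mathbb N}$.

\begin{proposition}\label{exist}
The laws of $(x_k^L,W_k^L)_{k\in\mathbb N}$ are tight, and every limit point is a weak solution of (\ref{sde}) on $[0,\infty)$ with initial law $\mu$. Almost surely there are no collisions, and only finitely many particles visit a bounded set in a bounded time. The law $\mu_t$ of $\{x_k(t):k\in\mathbb N\}$ is homogeneous with density $\rho$ and $\int U_Q\,d\mu_t\leq C$. Along the converging subsequence, $F(\mu_t)\leq\liminf\mathcal F(f_t^L)$.
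\end{proposition}

\begin{proof}
Fix $T$ and a H\"older exponent in $(1/\alpha,1/2)$. By Lemma \ref{paths}, the sum of the squared H\"older seminorms on $[0,T]$ of the paths starting in a given ball has bounded mean. This gives tightness, and H\"older continuity of the limit paths.

The $r$-neighbourhood of the $i$-th path up to time $T$ has volume
\[
v_i\leq C\Big(1+r+\sup_{t\leq T}\big(|W_i(t)|+|W_i'(t)|\big)\Big)^d\Big(1+\int_0^T|\dot D_i|\,dt\Big).
\]
So $\langle\sum_iv_i^{3/2}\rangle$ is bounded uniformly in $L$. By translation invariance, the mean number of particles which start outside the ball of radius $r+r'$ and reach the ball of radius $r$ by time $T$ is at most
\[
\Big\langle\sum_iv_i1_{\{\sup_{t\leq T}|x_i(t)-x_i(0)|\geq r'\}}\Big\rangle .
\]
This tends to zero as $r'\to\infty$, uniformly in $L$. Thus, outside an event of arbitrarily small probability, only the first $k_0$ particles reach the ball of radius $r$, with $k_0$ independent of $L$. The same then holds in the limit, and the periodic configurations at time $t$ converge in law to $\mu_t$. By Fatou's lemma, $\int_0^T|x_j-x_k|^{-\alpha}dt<\infty$ almost surely for $j\neq k$. The H\"older exponent exceeds $1/\alpha$, so collisions are impossible.

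Pass to an almost surely convergent realization and consider the integrated equation for $x_k$. Each term of the drift converges, since the limit paths do not collide. Choose $r$ and then $k_0$ large. Outside an event of small probability, $|x_k|\leq r/2$ on $[0,T]$ and the terms with $j>k_0$ contribute at most
\[
C\int_0^T\sum_{j:\,|x_j(t)|>r/2}|x_j(t)|^{-d-1}dt .
\]
This has mean at most $CT/r$, before the limit and, by Fatou's lemma, after it. So the drift is absolutely integrable and (\ref{sde}) holds. Any fixed finite set of labels refers to distinct particles of $\T$ with probability tending to one. Hence the $W_k$ are independent Brownian motions, with increments independent of the past of the whole system.

Homogeneity and the bound on $U_Q$ pass to the limit. The variables $n_Q^2$ are uniformly integrable, because $m>2$. So the density and the contribution of the negative part of $V$ to the energy converge, while the positive part is handled by Fatou's lemma. By superadditivity, $\langle\log f_t^L\rangle$ dominates the entropy per volume of the projection onto any cube of dyadic side at most $L$. The latter entropy is lower semicontinuous. This proves the last assertion.
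\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $d\geq2$, let $V$ satisfy Assumptions 1 and 2, and let $\beta>0$ be arbitrary. Let $\mu$ be an admissible state with density $\rho$, and let $\mu_t$ be the laws of any solution of (\ref{sde}) given by Proposition \ref{exist}. Then, with $F$ and $\phi$ computed for $\beta V$,
\[
0\leq F(\mu_t)-\phi(\rho)\leq C\Big(\frac1{\log t}+\Delta_\mu(t^{1/4})\Big)^\delta,\qquad t\geq3,
\]
where $\delta>0$ depends only on $d,\alpha,\kappa,p$, and $C$ does not depend on $t$.

If $\mu$ is ergodic under translations, then $F(\mu_t)\to\phi(\rho)$. In this case the family $(\mu_t)$ is relatively compact, and each of its limit points as $t\to\infty$ is a homogeneous tempered Gibbs measure with density $\rho$ and activity $e^{\phi'(\rho)}$.
\end{theorem}

\begin{proof}
The lower bound is part of Theorem \ref{known}. For the upper bound let $L\to\infty$ in Theorem \ref{torus} with $T=t$, and use Proposition \ref{exist} and the continuity of $\phi$. If $\mu$ is ergodic, then $\Delta_\mu(R)\to0$ by the mean ergodic theorem. The bound $\int U_Q\,d\mu_t\leq C$ gives relative compactness and excludes multiple points in the limit. As at the end of the previous proof, a limit point $\mu_\infty$ has density $\rho$ and satisfies $F(\mu_\infty)\leq\lim F(\mu_t)=\phi(\rho)$. Theorem \ref{known} completes the proof.
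\end{proof}

If the initial state has an integrable truncated pair correlation, then $\Delta_\mu(R)\leq CR^{-d/2}$, and the excess free energy is $O((\log t)^{-\delta})$. Relative compactness also gives the following consequence.

\begin{corollary}
Let $\mu$ be admissible and ergodic. Suppose that only one homogeneous tempered Gibbs measure $\mu_\infty$ has density $\rho$ and activity $e^{\phi'(\rho)}$. Then $\mu_t\to\mu_\infty$ weakly. In particular, $L_{\mu_t}(\theta)\to L_{\mu_\infty}(\theta)$ for all continuous compactly supported $\theta$ with $|1+\theta|\leq1$.
\end{corollary}

The hypothesis holds at small densities \cite{Ru70}. It also holds whenever exactly two ergodic phases with different densities coexist, and the limit is then the mixture prescribed by the lever rule.

\begin{remark}
Uniqueness of solutions of (\ref{sde}) is not claimed. Theorem \ref{main} applies to every limit of the periodic dynamics. States of infinite energy, such as the Poisson measure, are not covered. The logarithmic rate reflects the factor $\exp(\ell^{A'})$ in Proposition \ref{block}, which allows for arbitrary energy barriers inside a block. We do not know whether some potentials in our class relax this slowly. In the gas phase one expects a power law.
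\end{remark}

\begin{thebibliography}{JKSZ25}

\bibitem[AKR98]{AKR} S.~Albeverio, Yu.~G. Kondratiev, and M.~R\"ockner. Analysis and geometry on configuration spaces: The Gibbsian case. {\em J. Funct. Anal.}, 157:242--291, 1998.

\bibitem[BL99]{BL} P.~Butt\`a and J.~L. Lebowitz. Hydrodynamic limit of Brownian particles interacting with short and long range forces. {\em J. Statist. Phys.}, 94:653--694, 1999.

\bibitem[FHJ19]{FHJ} F.~Frommer, M.~Hanke, and S.~Jansen. A note on the uniqueness result for the inverse Henderson problem. {\em J. Math. Phys.}, 60:093303, 2019.

\bibitem[F\"ol86]{Fol} H.~F\"ollmer. Time reversal on Wiener space. In {\em Stochastic Processes -- Mathematics and Physics}, Lecture Notes in Math. 1158, pages 119--129. Springer, 1986.

\bibitem[FOT11]{FOT} M.~Fukushima, Y.~Oshima, and M.~Takeda. {\em Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, 2nd edition, 2011.

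\bibitem[Fri87]{Fri} J.~Fritz. Gradient dynamics of infinite point systems. {\em Ann. Probab.}, 15:478--514, 1987.

\bibitem[FRZ98]{FRZ} J.~Fritz, S.~Roelly, and H.~Zessin. Stationary states of interacting Brownian motions. {\em Studia Sci. Math. Hungar.}, 34:151--164, 1998.

\bibitem[Geo94]{Ge94} H.-O. Georgii. Large deviations and the equivalence of ensembles for Gibbsian particle systems with superstable interaction. {\em Probab. Theory Relat. Fields}, 99:171--195, 1994.

\bibitem[Geo95]{Ge95} H.-O. Georgii. The equivalence of ensembles for classical systems of particles. {\em J. Statist. Phys.}, 80:1341--1378, 1995.

\bibitem[GJ20]{GJ} N.~Gozlan and N.~Juillet. On a mixture of Brenier and Strassen theorems. {\em Proc. Lond. Math. Soc.}, 120:434--463, 2020.

\bibitem[GPV88]{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. {\em Comm. Math. Phys.}, 118:31--59, 1988.

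\bibitem[HL25]{HL} R.~Herry and T.~Lebl\'e. Gradient flow of the infinite-volume free energy for lattice systems of continuous spins. arXiv:2502.06500, 2025.

\bibitem[Hol71]{Hol} R.~Holley. Free energy in a Markovian model of a lattice spin system. {\em Comm. Math. Phys.}, 23:87--99, 1971.

\bibitem[JKSZ25]{JKSZ} B.~Jahnel, J.~K\"oppl, Y.~Steenbeck, and A.~Zass. Reversible birth-and-death dynamics in continuum: free-energy dissipation and attractor properties. Preprint, 2025.

\bibitem[KKO05]{KKO} Yu.~G. Kondratiev, T.~Kuna, and M.~J. Oliveira. Non-equilibrium stochastic dynamics of continuous systems and Bogoliubov generating functionals. arXiv preprint, 2005.

\bibitem[KRR04]{KRR} Yu.~G. Kondratiev, A.~L. Rebenko, and M.~R\"ockner. On diffusion dynamics for continuous systems with singular superstable interaction. {\em J. Math. Phys.}, 45:1826--1848, 2004.

\bibitem[Lan77]{Lan} R.~Lang. Unendlich-dimensionale Wienerprozesse mit Wechselwirkung I. {\em Z. Wahrsch. verw. Gebiete}, 38:55--72, 1977.

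\bibitem[Lio98]{Lio} P.-L. Lions. {\em Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}. Oxford University Press, 1998.

\bibitem[LZ88]{LZ} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\em Ast\'erisque}, 157--158:249--271, 1988.

\bibitem[MS26]{MS} C.~McSwiggen and S.~Serfaty. Hydrodynamics for hypersingular interactions by $\Gamma$-convergence of gradient flows. arXiv:2610.34136, 2026.

\bibitem[Osa96]{Osa} H.~Osada. Dirichlet form approach to infinite-dimensional Wiener processes with singular interactions. {\em Comm. Math. Phys.}, 176:117--131, 1996.

\bibitem[OV00]{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. {\em J. Funct. Anal.}, 173:361--400, 2000.

\bibitem[Rue69]{Ru69} D.~Ruelle. {\em Statistical Mechanics. Rigorous Results}. Benjamin, 1969.

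\bibitem[Rue70]{Ru70} D.~Ruelle. Superstable interactions in classical statistical mechanics. {\em Comm. Math. Phys.}, 18:127--159, 1970.

\bibitem[Ser18]{Ser} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:1209--1234, 2018.

\bibitem[Var91]{Var} S.~R.~S. Varadhan. Scaling limits for interacting diffusions. {\em Comm. Math. Phys.}, 135:313--353, 1991.

\bibitem[Yos96]{Yos} M.~W. Yoshida. Construction of infinite-dimensional interacting diffusion processes through Dirichlet forms. {\em Probab. Theory Relat. Fields}, 106:265--297, 1996.

\end{thebibliography}

\end{document}
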